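\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\title[Homology of unitary groups of finite factors]{Derivations and homology of unitary groups of matrix ultraproducts and free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the unitary group of a tracial ultraproduct of matrix algebras, or of a free group factor, is not acyclic. As a discrete group it has infinite dimensional rational homology in every positive even degree. The classes are detected by derivations. We prove that the free difference quotients extend to derivations defined on the whole von Neumann algebra, with values in the operators affiliated with $M\bar\otimes M^{\op}$. It follows that the first Connes--Shlyakhtenko $L^2$-Betti number of $L(\F_r)$ is at least $r-1$.
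\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a von Neumann algebra and let $U(M)$ be its unitary group, regarded as a discrete group. De la Harpe and McDuff \cite{HM} proved that $U(M)$ is acyclic when $M$ is properly infinite, that is, $H_p(U(M);\Z)=0$ for all $p>0$. Their method needs room for infinitely many orthogonal copies of the identity, and a II$_1$ factor does not have this room. For a II$_1$ factor one still has $H_1(U(M);\Z)=0$, by a theorem of Broise \cite{Br}. This raises the question whether the higher homology vanishes too, and first of all whether every central extension of $U(M)$ splits.

We consider two classes of factors. The first consists of the \emph{matrix ultraproducts}
$$\MM=\prod_{n\to\omega}\big(M_{d(n)}(\C),\tau\big),$$
where $d(n)\to\infty$, $\omega$ is a free ultrafilter and $\tau$ is the normalized trace. The groups $U(\MM)$ are the universal hyperlinear groups \cite{Pe}. Alekseev and Thom \cite{AT} have shown that there are continuum many non-isomorphic matrix ultraproducts. The second class consists of the free group factors $L(\F_r)$.

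For a tracial von Neumann algebra $M$, let $\UU=\UU_M$ be the algebra of closed densely defined operators affiliated with $M\bar\otimes M^{\op}$. It is an $M$-bimodule under $a\cdot\xi\cdot b=(a\otimes b^{\op})\xi$. A \emph{derivation} is a linear map $D:M\to\UU$ with $D(ab)=a\cdot D(b)+D(a)\cdot b$. No continuity is required.

There are two main results. The first one supplies the derivations from which our cohomology classes are built, and it has other uses.

\begin{theo}\label{theo:der}
Every matrix ultraproduct $\MM$ contains a free semicircular family $x_1,x_2,\dots$ with the following property. Let $1\le r\le\infty$, and let $M\subset\MM$ be a von Neumann subalgebra containing $x_i$ for all $i\le r$. Then there are derivations $D_j:M\to\UU_M$ with
$$D_j(x_i)=\delta_{ij}\,1\otimes1\qquad(i,j\le r).$$
This applies in particular to $M=\MM$ and to $M=W^*(x_i:i\le r)\cong L(\F_r)$.
\end{theo}

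The main ingredient is a form of Sard's theorem whose constants are only exponential in the dimension (Theorem \ref{theo:sard}). An obstruction to extending $D_j$ would make a Gaussian matrix a nearly critical value of a projection, and the set of such values has too little volume.
\medskip

The second result gives a negative answer to the question above.

\begin{theo}\label{theo:hom}
Let $M$ be a matrix ultraproduct, or let $M=L(\F_r)$ with $2\le r\le\infty$. Then
$$\dim_\Q H_{2p}(U(M);\Q)=\infty\qquad\text{for every }p\ge1.$$
In particular $U(M)$ is not acyclic, and it has central extensions by $\Q$ that do not split.
\end{theo}

Connes and Shlyakhtenko \cite{CS} attached $L^2$-Betti numbers $\beta^{(2)}_p(M)$ to a tracial von Neumann algebra. They left open whether $\beta_1^{(2)}(L(\F_r))$ is nonzero. For free group factors, Theorem \ref{theo:der} can be restated in these terms.

\begin{cor}\label{cor:betti}
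For $2\le r\le\infty$ we have $\beta^{(2)}_1(L(\F_r))\ge r-1$.
\end{cor}

The results closest to Theorem \ref{theo:der} bound the free entropy dimension of a finite tuple by the dimension of the space of derivations of the algebra it generates. See \cite{CS}, which relies on \cite{BCG}, and the geometric arguments of Jung \cite{Ju} and Shlyakhtenko \cite{Sh}. Applied to a tuple $(x,y)$, they say that the algebra generated by $x$ and $y$ has many derivations. They do not say that these derivations are nonzero on $x$, which is what one needs in order to pass to all of $M$. This is why we estimate the \emph{projection} of the set of approximate matrix solutions, in the spirit of Yomdin's quantitative Sard theorem \cite{Y}.

Theorem \ref{theo:der} should also be set against the following result.

\begin{theo}[Popa--Vaes \cite{PV}]
Let $M$ be a II$_1$ factor. Every derivation $M\to\UU_M$ that is continuous from the norm topology to the measure topology is inner.
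\end{theo}

For $r\ge2$ the $D_j$ are not inner, because an inner derivation that vanishes on a semicircular element is zero. On a factor they are therefore discontinuous. Our construction of them uses the axiom of choice.

The method has limits. It says nothing about the hyperfinite II$_1$ factor or about homology in odd degrees, and it gives no upper bound in Corollary \ref{cor:betti}. We also do not know whether the analogue of Theorem \ref{theo:hom} holds for ultraproducts of symmetric groups.

Section \ref{sec:aff} collects the facts that we quote. In Section \ref{sec:hom} we deduce Theorem \ref{theo:hom} from Theorem \ref{theo:der}. In Section \ref{sec:der} we prove the volume estimate for general quadratic maps, and then apply it to matrices to obtain Theorem \ref{theo:der} and Corollary \ref{cor:betti}.

\section{Affiliated Operators}\label{sec:aff}

Our reference for affiliated operators and their dimension theory is \cite[Chapter 8]{Lu}. Let $(M,\tau)$ be a tracial von Neumann algebra and $\UU=\UU_M$. An element of $\UU$ with zero kernel is invertible in $\UU$. For example, $x\otimes1-1\otimes x^{\op}$ is invertible if $x=x^*$ has no eigenvalues.

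For a matrix $T$ over $\UU$, let $r(T)$ be the projection onto the closure of its range. Then $r(T)=TT'$ for some matrix $T'$ over $\UU$. Put
$$\rk T=(\Tr\otimes\tau\otimes\tau)(r(T)).$$
The identity matrix of size $h$ has rank $h$, and
$$\rk(S+T)\le\rk S+\rk T,\qquad \rk(ST)\le\min(\rk S,\rk T).$$

The rule $(a\otimes b^{\op})^t=b\otimes a^{\op}$ defines a trace preserving anti-automorphism of $M\bar\otimes M^{\op}$, which extends to $\UU$. The pairing $\langle\xi,\eta\rangle=\xi^t\eta\in\UU$ satisfies
\begin{equation}\label{eq:pair}
\langle a\cdot\xi,\eta\rangle=\langle\xi,\eta\cdot a\rangle,\qquad
\langle\xi\cdot a,\eta\rangle=\langle\xi,a\cdot\eta\rangle\qquad(a\in M).
\end{equation}

\begin{theo}[Berberian \cite{Be}]\label{theo:inj}
The ring $\UU$ is self-injective. Thus a homomorphism from a submodule of a left $\UU$-module $\Omega$ to $\UU$ extends to $\Omega$.
\end{theo}

The derivations $M\to\UU$ form a right $\UU$-module $\mathrm{Der}(M,\UU)$. The inner derivations $a\mapsto a\cdot\xi-\xi\cdot a$ form a submodule $\mathrm{Inn}(M,\UU)$. The next result is needed only for Corollary \ref{cor:betti}.

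\begin{theo}[Thom \cite{Th}]\label{theo:thom}
$\beta_1^{(2)}(M)=\dim_\UU\big(\mathrm{Der}(M,\UU)/\mathrm{Inn}(M,\UU)\big)$.
\end{theo}

Give the real space $H_n$ of Hermitian $n\times n$ matrices the Euclidean norm
\begin{equation}\label{eq:norm}
|X|^2=n\Tr X^2=n^2\tau(X^2).
\end{equation}
A GUE matrix is a standard Gaussian vector of $H_n$.

\begin{theo}[Voiculescu \cite{V1,V2}; see \cite{AGZ} for (a) in this form]\label{theo:voi}\
\begin{itemize}
\item[(a)] Let $X_i^{(n)}\in H_n$, $i,n\ge1$, be independent GUE matrices. Almost surely each sequence $(X_i^{(n)})_n$ is bounded in operator norm, and the joint moments converge to those of a free semicircular family.
\item[(b)] A free semicircular family of $r$ elements generates $L(\F_r)$.
\item[(c)] $L(\F_r)\cong M_\ell\big(L(\F_{1+\ell^2(r-1)})\big)$ for $2\le r\le\infty$ and all integers $\ell\ge1$.
\end{itemize}
\end{theo}

\section{Homology of the Unitary Group}\label{sec:hom}

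We use the bar complex, in which $\partial[g|h]=[g]+[h]-[gh]$. The first lemma is a uniform version of Broise's theorem. The argument is the infinite repetition trick of Fack and de la Harpe \cite{FH}.

\begin{lem}\label{lem:comm}
In a II$_1$ factor $M$, every unitary $w$ is a product of five commutators of unitaries. Hence $[w]$ is the boundary of a sum of $19$ terms $\pm[g|h]$ with $g,h\in U(M)$.
\end{lem}

\begin{proof}
A unitary commutes with some projection of trace $1/2$. So we may view $M$ as an algebra of $2\times2$ matrices and write
$$w=\diag(a,b)=\diag(a,a^{-1})\diag(1,ab).$$
The first factor is the commutator of $\diag(a,1)$ and the flip. The second has the form $w_1+(1-e_1)$, where $\tau(e_1)=1/2$ and $w_1\in U(e_1Me_1)$.

Complete $e_1$ to a partition of unity by projections $e_k$ of trace $2^{-k}$. Suppose that $w_k\in U(e_kMe_k)$ is given. Split $e_k$ into two halves commuting with $w_k$. Together with $e_{k+1}$ they make the corner of $e_k+e_{k+1}$ an algebra of $3\times3$ matrices, in which $w_k=\diag(a,b,0)$. Put $w_{k+1}=\diag(0,0,ab)$. Then
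$$z_k=w_k+w_{k+1}^*=\diag(a,a^{-1},1)\diag(1,ab,(ab)^{-1})$$
is a product of two commutators in that corner. Finally
$$w_1+(1-e_1)=\Big(\sum_{k\text{ odd}}z_k\Big)\Big(e_1+\sum_{k\text{ even}}z_k\Big).$$
In each bracket the terms lie in orthogonal corners, so each bracket is a product of two commutators.

If $\gamma=aba^{-1}b^{-1}$, then $[\gamma]=\partial([\gamma|ba]+[b|a]-[a|b])$. Five commutators therefore need $15$ terms, and multiplying them together needs $4$ more.
\end{proof}

We now construct cocycles. Let $M_0$ be a II$_1$ factor with derivations $D_1,\dots,D_R$ into $\UU=\UU_{M_0}$. For $\ell\ge1$, the space $M_\ell(\UU)$ is a bimodule over $M_\ell(M_0)$ by matrix multiplication. Applied to each entry, $D_j$ is a derivation into this bimodule. The pairing
$$\langle\xi,\eta\rangle=\sum_{a,b}\xi_{ab}^t\,\eta_{ba}\in\UU$$
again satisfies \eqref{eq:pair}. It is therefore invariant under the action $\xi\mapsto g\cdot\xi\cdot g^{-1}$ of $U(M_\ell(M_0))$. Put $\theta_j(g)=D_j(g)\cdot g^{-1}$. Then
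$$\theta_j(gh)=\theta_j(g)+g\cdot\theta_j(h)\cdot g^{-1}.$$
Consequently the cup products
\begin{equation}\label{eq:cocycle}
c_{ij}(g,h)=\langle\theta_i(g),\,g\cdot\theta_j(h)\cdot g^{-1}\rangle
\end{equation}
form a $2$-cocycle $c=(c_{ij})$ on $U(M_\ell(M_0))$ with values in the trivial module $M_R(\UU)$. This is modelled on Goldman's description \cite{Go} of the symplectic form on the representations of a surface group.

On diagonal matrices, $c$ is the sum of the cocycles for $\ell=1$ evaluated on the diagonal entries. For $\ell=1$, put $\pi(g)=g\otimes(g^{-1})^{\op}$. Then $\pi(g)^t=\pi(g)^{-1}$ and
$$c_{ij}(g,h)=\theta_i(g)^t\,\pi(g)\,\theta_j(h).$$
This matrix is a column times a row, so
\begin{equation}\label{eq:rankone}
\rk c(g,h)\le1\qquad(g,h\in U(M_0)).
\end{equation}

\begin{lem}\label{lem:cycles}
Let $k\ge1$, $b=38k+2$ and $R=kb$. Suppose that $M_0$ contains self-adjoint elements $x_1,\dots,x_R$ and has derivations with $D_j(x_i)=\delta_{ij}1\otimes1$. After multiplying each $D_j$ on the right by an invertible element of $\UU$, there are $2$-cycles $z_1,\dots,z_k$ of $U(M_0)$ such that $c(z_1),\dots,c(z_k)$ are linearly independent over $\Q$.
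\end{lem}

\begin{proof}
Let $a_j=(x_j-\sqrt{-1})^{-1}$, and let $u_j=1+2\sqrt{-1}\,a_j$ be the Cayley transform of $x_j$. Then $D_j(u_i)=0$ for $i\ne j$, and $D_j(u_j)=-2\sqrt{-1}\,a_j\otimes a_j^{\op}$ is invertible. So we can normalize the $D_j$ to have $\theta_j(u_i)=\delta_{ij}$.

We construct $z_1$ from $u_1,\dots,u_b$. Let
$$C=\sum_{j=2}^b[u_1\cdots u_{j-1}|u_j],\qquad C'=\sum_{j=1}^{b-1}[u_b\cdots u_{j+1}|u_j].$$
Then $\partial(C-C')=[u_b\cdots u_1]-[u_1\cdots u_b]$. By Lemma \ref{lem:comm}, adding $38$ terms $\pm[g|h]$ to $C-C'$ gives a cycle $z_1$.

For $i<j$ we have $\theta_i(u_1\cdots u_{j-1})=\pi(u_1\cdots u_{i-1})$, and for $i\ge j$ this quantity is zero. Hence the only nonzero entries of $c(C)$ are
$$c_{ij}(C)=\pi(u_iu_{i+1}\cdots u_{j-1}),\qquad 1\le i<j\le b.$$
In the same way, the only nonzero entries of $c(C')$ are
$$c_{ij}(C')=\pi(u_iu_{i-1}\cdots u_{j+1}),\qquad b\ge i>j\ge1.$$
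Let $S$ be the $b\times b$ matrix with $\pi(u_i)$ in position $(i,i+1)$ and zeros elsewhere. Let $S'$ be the one with $\pi(u_i)$ in position $(i,i-1)$. The nonzero block of $c(C-C')$ is
$$(1-S)^{-1}-(1-S')^{-1}=(1-S)^{-1}(S-S')(1-S')^{-1}.$$
If we delete the first column and last row of $S-S'$, we get a triangular matrix with invertible diagonal. So this block has rank at least $b-1$.

Define $z_2,\dots,z_k$ likewise from the other $k-1$ groups of $b$ consecutive unitaries. By \eqref{eq:rankone}, a nontrivial rational combination of the $c(z_a)$ is a block diagonal matrix of rank at least $b-1$ plus a matrix of rank at most $38k$. Since $b-1>38k$, it is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hom}]
Fix $p,k\ge1$, let $R$ be as in Lemma \ref{lem:cycles}, and take $\ell\ge\max(p,R)$. Write $M=M_\ell(M_0)$. If $M$ is a matrix ultraproduct, then $M_0$ is the matrix ultraproduct with dimensions $\lfloor d(n)/\ell\rfloor$. If $M=L(\F_r)$, then $M_0$ is a free group factor on at least $\ell$ generators, by Theorem \ref{theo:voi}(c). In both cases Theorem \ref{theo:der} shows that Lemma \ref{lem:cycles} applies to $M_0$.

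Compose $c$ with suitable $\Q$-linear functionals on $M_R(\UU)$. This gives classes $\alpha_1,\dots,\alpha_k\in H^2(U(M);\Q)$ whose restrictions $\alpha_a^0$ to the first diagonal copy of $U(M_0)$ satisfy $\alpha_a^0(z_{a'})=\delta_{aa'}$.

Let $\iota:U(M_0)^p\to U(M)$ be the embedding in the first $p$ diagonal entries. By the remark after \eqref{eq:cocycle}, $\iota^*\alpha_a=\sum_{i=1}^p\mathrm{pr}_i^*\alpha_a^0$. Therefore the $p$-th cup powers satisfy
$$\alpha_a^{\,p}\big(\iota_*(z_{a'}\times\cdots\times z_{a'})\big)=p!\,\delta_{aa'}.$$
So $H_{2p}(U(M);\Q)$ has dimension at least $k$, and $k$ was arbitrary. Each $\alpha_a$ defines a central extension by $\Q$ that does not split.
\end{proof}

\section{Extension of Derivations}\label{sec:der}

We begin with a volume estimate in which matrices play no role. Throughout, $v_d(t)$ is the volume of the ball of radius $t$ in $\R^d$. For a linear map $T$ between Euclidean spaces, $\|T\|_{HS}$ is its unnormalized Hilbert--Schmidt norm, and $\nu(T,a)$ is the number of its singular values greater than $a$. We have
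\begin{equation}\label{eq:weyl}
\nu(T,2a)\le\nu(T',a)+a^{-2}\|T-T'\|_{HS}^2 .
\end{equation}
We write $V(T,a)$ for the span of the eigenvectors of $T^*T$ with eigenvalue at most $a^2$. It has codimension $\nu(T,a)$. All the sets whose volume we take are semialgebraic, hence measurable.

\subsection{Quadratic Maps}

\begin{lem}\label{lem:area}
Let $G:\R^N\times\R^{N_1}\to\R^{N_2}$ be a polynomial map of degree at most $2$, such that $|w|\le C_G(1+|G(x,w)|)$ for some constant $C_G$. Let $t,h>0$ and $0<\theta\le1$. Suppose that at every point with $|x|\le t$ and $|G(x,w)|\le2t$ there is a subspace $L\subset\R^N$ of dimension at least $h$ such that
\begin{equation}\label{eq:flat}
|e\cdot u|\le\theta\,|e|\,|dG(u,v)|\qquad(e\in L,\ u\in\R^N,\ v\in\R^{N_1}).
\end{equation}
Then the set $E=\{x:|x|\le t,\ |G(x,w)|\le t\text{ for some }w\}$ satisfies
$$\vol E\le\theta^h\,2^{2N+N_2}\,3^{N_1}\,v_N(3t).$$
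\end{lem}

\begin{proof}
By Sard's theorem the map $\nabla_w|G|^2:\R^{N+N_1}\to\R^{N_1}$ has regular values $a$ arbitrarily near $0$. For such $a$, the set $W=\{\nabla_w|G|^2=a\}$ is a smooth $N$-dimensional manifold, cut out transversally by $N_1$ equations of degree at most $3$.

Let $x\in E$. The function $w\mapsto|G(x,w)|^2-a\cdot w$ attains its minimum, and a minimizer gives a point of $W$. At this point
$$|G|^2\le t^2+|a|\,C_G(2+t+|G|).$$
If $|a|$ is small enough, independently of $x$, this forces $|G|\le2t$. So $E$ is contained in the projection of $W'=W\cap\{|x|\le t,\ |G|\le2t\}$, and
$$\vol E\le\int_{W'}|dx|,\qquad dx=dx_1\wedge\cdots\wedge dx_N .$$

Put $\Psi=(x,G):W\to\R^{N+N_2}$. For a set $I$ of $N$ coordinates of the target, let $\Psi_I:W\to\R^N$ be the corresponding map, and let $d\Psi_I$ be the pullback of the volume form. At a point of $W'$ where $dx\ne0$, the map $\Psi$ is an immersion and induces an inner product on the tangent space. For a unit vector $e\in\R^N$, the covector $(u,v)\mapsto e\cdot u$ has norm at most $1$. If $e\in L$, it has norm at most $\theta$, by \eqref{eq:flat}. Take an orthonormal basis of $\R^N$ adapted to $L$. Hadamard's inequality and the Cauchy--Binet formula give
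$$|dx|\le\theta^h\Big(\sum_I|d\Psi_I|^2\Big)^{1/2}\le\theta^h\sum_I|d\Psi_I|\qquad\text{on }W'.$$

Fix $I$ and $b\in\R^N$. The points of $W$ where $\Psi_I=b$ and $d\Psi_I\ne0$ are nonsingular solutions of $N_1$ equations of degree at most $3$ and $N$ equations of degree at most $2$. By B\'ezout's theorem there are at most $3^{N_1}2^N$ of them. Since $|\Psi|\le3t$ on $W'$, the area formula gives
$$\int_{W'}|d\Psi_I|\le3^{N_1}2^N v_N(3t).$$
There are at most $2^{N+N_2}$ sets $I$, and the lemma follows.
\end{proof}

\begin{theo}\label{theo:sard}
Given integers $m,s\ge1$ and numbers $K\ge1$, $0<\epsilon<1$, there are $C,\sigma_0>0$ such that the following holds for all $N\ge1$ and $0<\sigma<\sigma_0$. Let $F:\R^N\times\R^{mN}\to\R^{sN}$ be a polynomial map of degree at most $2$. At $z=(x,y)$, write its Jacobian as $J(z)=(B(z),A(z))$, where $B=d_xF$ and $A=d_yF$. Assume that
\begin{equation}\label{eq:lip}
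\|J(z)-J(z')\|_{HS}\le K|z-z'|\qquad\text{for all }z,z'.
\end{equation}
Let $Z$ be the set of points $z$ with
\begin{equation}\label{eq:Z}
|z|\le K\sqrt N,\quad|F(z)|\le\sigma\sqrt N,\quad\nu(J(z),\epsilon)\ge\nu(A(z),\sigma)+\epsilon N .
\end{equation}
Then the projection of $Z$ to $\R^N$ has volume at most $(C\sigma^{\epsilon/8})^N v_N(\sqrt N)$.
\end{theo}

The difficulty is that an upper bound on $\nu(A(z),\sigma)$ is not a condition of bounded degree, so it cannot be put into Lemma \ref{lem:area} as it stands. We replace it by the existence of a bounded number of approximate null vectors of $A(z)$, some of whose coordinates are prescribed at random.

\begin{proof}
Set
$$k=\lceil8(m+2)/\epsilon\rceil,\qquad\kappa=K+k+2,\qquad t=\kappa\sqrt N,\qquad\rho=\frac{\epsilon^2}{8K\kappa}.$$
The constants $C_1,C_2,\dots$ and the required smallness of $\sigma$ will depend only on $m,s,K,\epsilon$.

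\smallskip
\emph{Step 1: reduction to one piece.}
For $z\in Z$, the space $V(A(z),\sigma)\subset\R^{mN}$ has dimension $mN-\nu(A(z),\sigma)$. By the Cauchy--Binet formula there is a set $I$ of that many coordinates such that the coordinate projection $\Pi:V(A(z),\sigma)\to\R^I$ has determinant at least $2^{-mN/2}$ in absolute value. The ball $|z|\le K\sqrt N$ can be covered by $(1+4K/\rho)^{(m+1)N}$ balls of diameter $\rho\sqrt N$. Thus $Z$ is a union of at most $C_1^N$ pieces, each of which lies in one small ball and admits one common $I$.

It is enough to treat one nonempty piece $Z'$. Let $E'$ be its projection to $\R^N$, and fix $z_0\in Z'$. Put $q=|I|$ and $p=mN-q$. Then $\nu(A(z),\sigma)=p$ on $Z'$.

\smallskip
\emph{Step 2: a random quadratic map.}
Let $g_1,\dots,g_k$ be independent and uniformly distributed in the ball of radius $\sqrt N$ in $\R^I$, and write $g=(g_1,\dots,g_k)$. Let $\xi_i$ range over the vectors of $\R^{mN}$ with $\Pi\xi_i=g_i$. Let $w$ consist of $y$ and the remaining coordinates of $\xi_1,\dots,\xi_k$. Define
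$$G_g(x,w)=\Big(\frac{z-z_0}{\rho},\ \frac{F(z)}{\sigma},\ \xi_1,\dots,\xi_k,\ \frac{A(z)\xi_1}{\sigma},\dots,\frac{A(z)\xi_k}{\sigma}\Big).$$
This map has degree at most $2$ and satisfies the growth condition of Lemma \ref{lem:area}, with $N_1,N_2\le C_2N$. Let $E_g$ be the set which that lemma associates with $G_g$ and $t$.

Let $z=(x,y)\in Z'$. With probability at least $2^{-kmN/2}$, every $g_i$ equals $\Pi\xi_i$ for some $\xi_i\in V(A(z),\sigma)$ with $|\xi_i|\le\sqrt N$. In that case $|G_g|^2\le(2k+2)N\le t^2$, so $x\in E_g$. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\vol E'\le2^{kmN/2}\ {\mathbb E}\,\vol E_g .
\end{equation}

We record what happens at a point where $|G_g|\le2t$. There $|z-z_0|\le2\kappa\rho\sqrt N$. By \eqref{eq:weyl}, \eqref{eq:lip} and the choice of $\rho$,
\begin{equation}\label{eq:J}
|z|\le(K+1)\sqrt N,\qquad\nu(J(z),\epsilon/2)\ge p+\tfrac34\epsilon N .
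\end{equation}
Call $g$ \emph{bad} if there is a point with $|G_g|\le2t$ and $\nu(A(z),\sqrt\sigma)>p+\frac12\epsilon N$.

\smallskip
\emph{Step 3: bad $g$ are rare.}
Put $\beta=10K\kappa\sqrt\sigma$, and assume $\beta\le1$. Let $T_g$ be the set of $z'$ with $|z'|\le(K+2)\sqrt N$ such that
\begin{itemize}
\item[(i)] $\nu(A(z'),\sqrt\sigma/2)\ge p+\frac14\epsilon N$;
\item[(ii)] each $g_i$ is within $\beta\sqrt N$ of the subspace $\Pi V(A(z'),\sqrt\sigma/2)$.
\end{itemize}
We claim that $\vol T_g\ge\frac12v_{(m+1)N}(\sigma\sqrt N)$ when $g$ is bad.

Let $z,\xi_1,\dots,\xi_k$ witness that $g$ is bad. Let $z'=z+\zeta$, with $\zeta$ uniform in the ball of radius $\sigma\sqrt N$. By \eqref{eq:weyl} and \eqref{eq:lip},
$$\nu(A(z),\sqrt\sigma)\le\nu(A(z'),\sqrt\sigma/2)+4K^2\sigma N .$$
So (i) always holds once $\sigma$ is small. The second derivative of $F$ is constant and symmetric, whence
$$(A(z')-A(z))\xi_i=\big(J(0,\xi_i)-J(0,0)\big)\zeta .$$
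The covariance of $\zeta$ is at most $\sigma^2$ times the identity. So \eqref{eq:lip} gives
$${\mathbb E}_\zeta\sum_i|(A(z')-A(z))\xi_i|^2\le\sigma^2K^2\sum_i|\xi_i|^2\le4\sigma^2K^2t^2 .$$
With probability at least $1/2$, the sum on the left is at most $8\sigma^2K^2t^2$. Since $|A(z)\xi_i|\le2\sigma t$, we then have $|A(z')\xi_i|\le5K\sigma t$ for all $i$. It follows that $\xi_i$ is within $10K\sqrt\sigma\,t=\beta\sqrt N$ of $V(A(z'),\sqrt\sigma/2)$. Applying $\Pi$ gives (ii), and the claim is proved.

Now fix $z'$ satisfying (i). The subspace in (ii) has some codimension $h\ge\epsilon N/4$ in $\R^I$. The probability that $g_i$ lies in the tube of radius $\beta\sqrt N$ around it is at most
$$\beta^h\,\frac{v_h(1)\,v_{q-h}(1)}{v_q(1)}\le\beta^h2^{q/2}\le\big(\beta^{\epsilon/4}2^{m/2}\big)^N .$$
Here we used that a product of two unit balls lies in a ball of radius $\sqrt2$. The $g_i$ are independent, so integration over $z'$ and the claim give
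\begin{equation}\label{eq:bad}
\mathrm{Prob}(g\text{ is bad})\le2\Big(\frac{K+2}{\sigma}\Big)^{(m+1)N}\big(\beta^{\epsilon/4}2^{m/2}\big)^{kN}\le(C_3\sigma)^N .
\end{equation}
The last inequality holds because $k\epsilon/8\ge m+2$.

\smallskip
\emph{Step 4: the other $g$.}
Suppose that $g$ is not bad, and consider a point with $|G_g|\le2t$. In $\R^{sN}$ put
$$\Lambda=V(J^*,\epsilon/2)^\perp\cap V(A^*,\sqrt\sigma).$$
By \eqref{eq:J}, the first space has dimension at least $p+\frac34\epsilon N$. The second has codimension at most $p+\frac12\epsilon N$. So $\dim\Lambda\ge\epsilon N/4$. For $\lambda\in\Lambda$ and small $\sigma$,
$$|B^*\lambda|\ge|J^*\lambda|-|A^*\lambda|\ge\tfrac14\epsilon|\lambda| .$$
Hence $L=B^*\Lambda$ also has dimension at least $\epsilon N/4$.

Let $e=B^*\lambda\in L$. Let $(u,v)$ be a variation of $(x,w)$, and let $v'$ be the $y$-component of $v$. The first two entries of $G_g$ show that
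$$|v'|\le|dG_g(u,v)|,\qquad|Bu+Av'|\le\sigma|dG_g(u,v)| .$$
Therefore
$$|e\cdot u|=|\lambda\cdot(Bu+Av')-A^*\lambda\cdot v'|\le\frac{8\sqrt\sigma}{\epsilon}\,|e|\,|dG_g(u,v)| .$$
Lemma \ref{lem:area} applies with $\theta=8\sqrt\sigma/\epsilon$ and $h=\epsilon N/4$. It gives
$$\vol E_g\le(C_4\sigma^{\epsilon/8})^Nv_N(\sqrt N).$$
For bad $g$ we use the trivial bound $\vol E_g\le\kappa^Nv_N(\sqrt N)$. Together with \eqref{eq:fubini} and \eqref{eq:bad}, this proves the theorem.
\end{proof}

\subsection{Matrix Algebras}

Call a noncommutative polynomial in self-adjoint variables \emph{admissible} if it is self-adjoint, has degree at most $2$, and has coefficients in $\Q(\sqrt{-1})$. There are countably many of them. For a variable $y$, let $\partial_y$ be the free difference quotient. It sends a monomial to the sum of $a\otimes b^{\op}$ over all ways of writing the monomial as $ayb$.

Let $P=(P_1,\dots,P_s)$ be admissible polynomials in finitely many of the variables $x_1,x_2,\dots$ and in $y_1,\dots,y_m$. Fix $j$. We form the matrices
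$$A_P=(\partial_{y_l}P_a)_{a\le s,\ l\le m},\qquad B_P=(\partial_{x_j}P_a)_{a\le s},\qquad J_P=(B_P,A_P).$$

\begin{lem}\label{lem:generic}
Every matrix ultraproduct $\MM$ contains a free semicircular family $x=(x_1,x_2,\dots)$ with the following property. For all $P$ and $j$ as above, and all self-adjoint $y_1,\dots,y_m\in\MM$ with $P(x,y)=0$,
$$\rk J_P(x,y)=\rk A_P(x,y).$$
\end{lem}

\begin{proof}
Let $X_i^{(n)}$ be independent GUE matrices and put $N=n^2$. Fix $P$ and $j$. Hold the $X^{(n)}_i$ with $i\ne j$ fixed, and regard $P$ as a map
$$F:H_n\times H_n^m\to H_n^s$$
of $x_j$ and $y$. It has degree at most $2$. Let $a\otimes b^{\op}$ act on $M_n(\C)$ by $H\mapsto aHb$. Then the complexification of the Jacobian of $F$ is $J_P$, evaluated on the matrices, and the two have the same singular values. Left or right multiplication by $Y\in H_n$ has Hilbert--Schmidt norm $|Y|$, by \eqref{eq:norm}. So \eqref{eq:lip} holds with a constant $K_P\ge1$ that depends only on $P$.

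Let $K\ge K_P$ be an integer and $\epsilon\in(0,1)$ a rational number. The standard Gaussian density on $\R^N$ is at most $(2\pi)^{-N/2}$, and $v_N(\sqrt N)\le(2\pi e)^{N/2}$. By Theorem \ref{theo:sard}, there is $\sigma=\sigma(P,j,K,\epsilon)>0$ such that the event
\begin{equation}\label{eq:event}
(X_j^{(n)},Y)\text{ satisfies \eqref{eq:Z} for some }Y\in H_n^m
\end{equation}
has probability at most $2^{-n^2}$ for every $n$. This holds conditionally on the other matrices, hence also unconditionally.

There are countably many data $(P,j,K,\epsilon)$. By the Borel--Cantelli lemma, almost surely each of the events \eqref{eq:event} occurs for only finitely many $n$. Fix a sample with this property for which Theorem \ref{theo:voi}(a) also holds. Let $x_i\in\MM$ be the class of the sequence $(X_i^{(d(n))})_n$. These elements form a free semicircular family.

Suppose that $P(x,y)=0$. Write $A=A_P(x,y)$ and $J=J_P(x,y)$. Clearly $\rk J\ge\rk A$; assume that the inequality is strict. Let $\mu_A$ and $\mu_J$ be the spectral measures of $AA^*$ and $JJ^*$ with respect to $\Tr\otimes\tau\otimes\tau$. Their masses on $(0,\infty)$ are the two ranks. So there is a rational $\epsilon\in(0,1)$ with
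$$\mu_J((\epsilon^2,\infty))>\mu_A((0,\infty))+\epsilon .$$
Represent $y$ by Hermitian matrices $Y_n$ of size $d(n)$ and of bounded operator norm. Put $z_n=(X_j^{(d(n))},Y_n)$ and $N=d(n)^2$. Choose an integer $K\ge K_P$ with $|z_n|\le K\sqrt N$ for all $n$, and let $\sigma=\sigma(P,j,K,\epsilon)$.

Since $P(x,y)=0$, we have $|F(z_n)|\le\sigma\sqrt N$ for $\omega$-almost all $n$. Let $A_n$ and $J_n$ be the Jacobians at $z_n$. Their operator norms are bounded. The eigenvalue counting measures of $A_nA_n^*$ and $J_nJ_n^*$, divided by $N$, converge along $\omega$ to $\mu_A$ and $\mu_J$ in moments, hence weakly. Therefore
$$\lim_\omega\frac{\nu(J_n,\epsilon)}{N}\ge\mu_J((\epsilon^2,\infty))>\mu_A([\sigma^2,\infty))+\epsilon\ge\lim_\omega\frac{\nu(A_n,\sigma)}{N}+\epsilon .$$
Thus \eqref{eq:event} occurs in dimension $d(n)$ for $\omega$-almost all $n$. As $d(n)\to\infty$, this contradicts the choice of the sample.
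\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:der}]
Take the family $x$ of Lemma \ref{lem:generic}. Fix $M$, $r$ and $j\le r$, and write $\UU=\UU_M$. Let $\Omega$ be the left $\UU$-module with one generator $da$ for each self-adjoint $a\in M$, and with the following relations:
\begin{itemize}
\item $dx_i=0$ for $i\le r$, $i\ne j$;
\item $\sum_l(\partial_lP)(a_1,\dots,a_h)\,da_l=0$ whenever $P$ is an admissible polynomial and $P(a_1,\dots,a_h)=0$.
\end{itemize}
We claim that $\xi\,dx_j=0$ in $\Omega$ only if $\xi=0$.

Such an equality expresses $\xi\,dx_j$, in the free module, as a finite combination of the relations. Let $P_1,\dots,P_s$ be the polynomials that occur, and let $\eta\in\UU^s$ be the row of their coefficients. Let $y_1,\dots,y_m$ be the distinct elements that occur, other than the $x_i$ with $i\le r$. We may assume $m,s\ge1$ by adding an unused variable and the zero polynomial. Then $P(x,y)=0$. Comparing the coefficients of the $dy_l$ and of $dx_j$ gives
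$$\eta A=0,\qquad\eta B=\xi,$$
where $A=A_P(x,y)$ and $B=B_P(x,y)$.

The ranks of $A$ and $J=(B,A)$ are the same whether computed over $M$ or over $\MM$, so they are equal by Lemma \ref{lem:generic}. Since $r(A)\le r(J)$, we get $r(A)=r(J)$. Now $\eta A=0$ implies $\eta\,r(A)=0$. Hence $\eta J=0$, and $\xi=0$ as claimed.

So $\xi\,dx_j\mapsto\xi$ is a well defined homomorphism on the submodule $\UU\,dx_j$. By Theorem \ref{theo:inj} it extends to $\phi:\Omega\to\UU$. For self-adjoint $a,b\in M$ put
$$D_j(a+\sqrt{-1}\,b)=\phi(da)+\sqrt{-1}\,\phi(db).$$
Then $D_j(x_i)=\delta_{ij}$ for $i\le r$. The linear relations make $D_j$ additive, and it commutes with multiplication by $\sqrt{-1}$. The real and imaginary parts of a product of two self-adjoint elements are admissible polynomials in these elements. So the Leibniz rule holds for such products, and hence for all products.

It remains to check that $D_j$ is $\C$-linear. For $\lambda\in\C$, applying $D_j$ to $\lambda x_j=x_j\lambda$ gives
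$$(x_j\otimes1-1\otimes x_j^{\op})\,D_j(\lambda)=0 .$$
The semicircle law has no atoms, so the first factor is invertible and $D_j(\lambda)=0$. The Leibniz rule now gives $D_j(\lambda a)=\lambda D_j(a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
Let $M=W^*(x_i:i\le r)\cong L(\F_r)$. Evaluating on the $x_i$ shows that the $D_j$ generate a free submodule of rank $r$ in $\mathrm{Der}(M,\UU)$. The module $\mathrm{Inn}(M,\UU)$ is a quotient of $\UU$, so its dimension is at most $1$. The result follows from Theorem \ref{theo:thom} and the additivity of dimension.
\end{proof}

\end{document}
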